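# Metric Diophantine approximation with arbitrary moving targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Khintchine's theorem holds for arbitrary moving targets, as conjectured by Hauke and Ramírez, and we obtain Schmidt's asymptotic formula in this generality. We also prove the inhomogeneous Duffin–Schaeffer conjecture in dimension two, again with moving targets and with an essentially optimal asymptotic formula. The second theorem extends to systems of linear forms and settles the remaining cases of two conjectures of Allen and Ramírez. Both proofs show that large overlaps between approximation sets concentrate near a few points, which can be removed at negligible cost.

## 1. Introduction

We study the inequality
$$|\mathbf qx-\mathbf u-\mathbf y_{\mathbf q}|<\psi(\mathbf q),\qquad \mathbf q\in\mathbb Z^n\setminus\{0\},\quad \mathbf u\in\mathbb Z^m,\tag{1}$$
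for almost every real $n\times m$ matrix $x$. The norm is the maximum norm. The target is *fixed* if $\mathbf y_{\mathbf q}\in\mathbb R^m$ is constant, and *moving* if it is arbitrary. We call $\psi$ *univariate* if it depends only on $|\mathbf q|$.

### 1.1 Previous results

**Monotone $\psi$, with $n=m=1$.** Khintchine (for $y=0$) and Szüsz [Sz] (for fixed $y$) proved that (1) has infinitely many solutions almost everywhere when $\sum\psi(q)=\infty$. Schmidt [Sc1, Sc2] obtained asymptotic formulae for nested targets. Hauke and Ramírez [HR, Conjecture 2] conjectured that the target may move. Michaud and Ramírez [MR] proved this under an extra divergence hypothesis, and also when $y_q$ takes finitely many values.

**Arbitrary $\psi$, without coprimality.** Gallagher [Ga] removed monotonicity for $n=1$, $m\ge2$, $\mathbf y=0$. Allen and Ramírez [AR1] treated univariate $\psi$ with $nm\geq 3$, allowing the target to move with $|\mathbf q|$. For fixed targets, the case $(n,m)=(2,1)$ is due to Kim [Ki], after partial results of Hauke [Ha]. The case $(1,2)$ is due to Allen, Hauke-Treuer and Ramírez [AHR]. The moving-target problem for $nm=2$ is [AR1, Conjecture 2].

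**Arbitrary $\psi$, with $\gcd(u_i,\mathbf q)=1$ for every $i$.** For $n=1$ and $\mathbf y=0$ this is the Duffin–Schaeffer problem. It was solved by Pollington and Vaughan [PV] for $m\ge2$ and by Koukoulopoulos and Maynard [KM] for $m=1$. O'Reilly [OR] gave an almost sharp homogeneous asymptotic formula for $m\ge2$.

Allen and Ramírez [AR2] proved the inhomogeneous univariate statement for $n\ge3$ and conjectured it for $n\le2$. Hauke and Ramírez [HR] proved it for $m\ge3$, with targets depending on $\gcd(\mathbf q)$. For $n=m=1$ it is false, by Hauke-Treuer, Maynard and Pollington [HMP] and by He and Liao [HL]. This left $(n,m)=(1,2),(2,1),(2,2)$ open even for fixed targets.

### 1.2 New results

Write $\mathbb T=\mathbb R/\mathbb Z$. In Theorems A and B, $\psi$ denotes a length rather than a radius.

**Theorem A.** *Let $\psi:\mathbb N\to[0,1]$ be non-increasing, with $\Psi(Q)=\sum_{q\le Q}\psi(q)\to\infty$. Let $I_q\subset\mathbb T$ be arbitrary arcs with $|I_q|\le\psi(q)$. Then for every $\varepsilon>0$ and almost every $x$,*
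$$\#\{q\le Q:qx\in I_q\}=\sum_{q\le Q}|I_q|+O\big(\Psi(Q)^{1/2}(\log\Psi(Q))^{2+\varepsilon}\big).$$

Taking $|I_q|=\psi(q)$ proves [HR, Conjecture 2]. The error term is the one Schmidt obtained in the homogeneous case.

For the second theorem, fix a set $\mathcal P$ of primes. The main examples are the empty set and the set of all primes. Put
$$\Lambda(k)=\prod_{p\mid k,\ p\in\mathcal P}(1-1/p)^{-1}.$$
Call $\mathbf u\in\mathbb Z^m$ *admissible* for $\mathbf q$ if no prime of $\mathcal P$ divides any of the numbers $\gcd(u_i,\mathbf q)$. We assume one of the following:

- **(I)** $m\ge2$ and $n\ge1$;
- **(II)** $m=1$, $n\ge2$, and $\psi$ is univariate.

**Theorem B.** *Assume (I) or (II). For each $\mathbf q\ne0$, let $B_{\mathbf q}\subset\mathbb R^m$ be an arbitrary axis-parallel cube of side $\psi(\mathbf q)$. Put*
$$\lambda(\mathbf q)=\frac{\psi(\mathbf q)}{\Lambda(\gcd\mathbf q)},\qquad \Phi(Q)=\sum_{0<|\mathbf q|\le Q}\lambda(\mathbf q)^m,$$
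*and suppose that $\lambda\le1$ and $\Phi(Q)\to\infty$. Then for every $\varepsilon>0$ and almost every $x$,*
$$\#\{(\mathbf q,\mathbf u):0<|\mathbf q|\le Q,\ \mathbf u\text{ admissible},\ \mathbf qx-\mathbf u\in B_{\mathbf q}\}=\Phi(Q)+O\big(\Phi(Q)^{1/2+\varepsilon}\big).$$

In both theorems the implied constant may depend on $x$. The exponent $1/2$ cannot be lowered, as one sees by choosing the centres independently at random and applying the law of the iterated logarithm.

**Corollary C.** *Assume (I) or (II), and let $\psi\ge0$ and the targets $\mathbf y_{\mathbf q}$ be otherwise arbitrary.*

*(a) If $\sum_{\mathbf q}\psi(\mathbf q)^m=\infty$, then (1) has infinitely many solutions for almost every $x$.*

*(b) If $\sum_{\mathbf q}\big(\psi(\mathbf q)\varphi(\gcd\mathbf q)/\gcd\mathbf q\big)^m=\infty$, then for almost every $x$, (1) has infinitely many solutions with $\gcd(u_i,\mathbf q)=1$ for all $i$.*

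The converses follow from the Borel–Cantelli lemma. Part (a) proves [AR1, Conjecture 2]. Part (b) proves [HR, Conjecture 1] and the case $m=2$ of [Ra, Conjecture 2.4]. Combined with [HMP, HL], it shows that **[AR2, Conjecture 1] holds exactly when $(n,m)\ne(1,1)$**.

The moving-target theorems of [AR2] on the primitivity constraints of Dani, Laurent and Nogueira [DLN] assume $nm>2$. When $nm\le2$ the only such constraint is $\gcd(\mathbf u,\mathbf q)=1$, and we obtain the missing cases.

**Corollary D.** *Let $nm\le2$, and let $B_q\subset\mathbb R^m$ be axis-parallel cubes with $\sum q^{n-1}|B_q|=\infty$. If $nm=1$, assume that $|B_q|$ is non-increasing. Then for almost every $x$ there are infinitely many primitive $(\mathbf u,\mathbf q)$ with $\mathbf qx-\mathbf u\in B_{|\mathbf q|}$.*

We do not settle the weak Duffin–Schaeffer problem with a moving target for $n=m=1$ [HR, Question 1]. A proof for fixed targets is announced in [OAI].

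### 1.3 Method and quoted results

A plain second-moment argument fails because the approximation sets overlap too much. For a fixed target, Gallagher and Schmidt repair this by discarding fractions that are not reduced, in a sense adapted to the target. A moving target supplies no such notion in advance. We prove that whenever the overlaps are large, they concentrate on a small set that can be discarded instead (Propositions 2 and 7). The first steps of Lemma 5 follow a scheme of Gowers [Go].

We use the following published results. Here $S$ and $P$ are finite nonempty subsets of $\mathbb Z^2$, and $M\ge10$.

- **Balog–Szemerédi–Gowers** [TV, §2.5]. If $s_1+s_2=s_3+s_4$ has at least $|S|^3/M$ solutions in $S$, then some $S'\subset S$ has $|S'|\ge M^{-O(1)}|S|$ and $|S'+S'|\le M^{O(1)}|S'|$.
- **Plünnecke–Ruzsa and Ruzsa covering** [TV, §§2.4, 6.5]. If $|S+S|\le M|S|$, then $|3S-2S|\le M^5|S|$. Any $S$ is covered by at most $|S+P|/|P|$ translates of $P-P$.
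- **Sanders** [Sa, Theorem 1.1]. If $|S+S|\le M|S|$, then $2S-2S$ contains a proper progression $P=\{\sum_{i\le r}t_iv_i:t_i\in\mathbb Z,\ |t_i|\le N_i\}$ with $r\le(\log M)^{O(1)}$ and $|P|\ge\exp(-(\log M)^{O(1)})|S|$.
- **Dyer–Harman** [DH]. For every finite $\mathcal S\subset\mathbb N$, we have $\sum_{q,r\in\mathcal S}\gcd(q,r)/\sqrt{qr}\ll_\varepsilon|\mathcal S|^{1+\varepsilon}$.

We write $[K]=\{1,\dots,K\}$ and $t_+=\max(t,0)$. The distance to the nearest integer is $\|\cdot\|$, and $\tau$ is the divisor function.

## 2. Second moments after pruning

The following is a variant of the Rademacher–Menshov argument.

**Lemma 1.** *Let $f_1,f_2,\ldots\ge0$ be square-integrable random variables with $\mu_i=\mathbb Ef_i\le1$, and let $U(W)\ge W$. Suppose that for each large $W=2^k$ we have an integer $N_W$ with $\sum_{i\le N_W}\mu_i\le W$, and variables $0\le g_i\le f_i$ depending on $W$, such that*
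$$\sum_{i\le N_W}\mathbb E(f_i-g_i)\ll1,\qquad\sum_{i,j\le N_W}(\mathbb Eg_ig_j-\mu_i\mu_j)_+\ll U(W).\tag{2}$$
*Then for every $\varepsilon>0$, almost surely,*
$$\max_{N\le N_W}\Big|\sum_{i\le N}(f_i-\mu_i)\Big|\ll U(W)^{1/2}(\log W)^{3/2+\varepsilon}.$$

We call the two sums in (2) the *loss* and the *excess*.

*Proof.* Put $\nu_i=\mathbb Eg_i\le\mu_i$. Since $(\sum\mu_i)^2-(\sum\nu_i)^2\ll W$, we have $\sum_{i,j}\operatorname{Cov}(g_i,g_j)_+\ll U(W)$.

Cut $[N_W]$ into at most $W+1$ consecutive blocks, each with $\sum\nu_i\le2$. For each $0\le s\le k+1$, group the blocks into consecutive runs of $2^s$ blocks. For fixed $s$, the variances of the sums $\sum g_i$ over the runs add up to $O(U(W))$.

An initial segment of blocks is a union of at most $k+2$ runs. By Cauchy–Schwarz, the maximum $X$ of $|\sum(g_i-\nu_i)|$ over these segments satisfies $\mathbb EX^2\ll k^2U(W)$. Since $g_i\ge0$, the maximum over all initial segments of $[N_W]$ is at most $X+2$.

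By Markov's inequality, outside an event of probability $O(k^{-1-2\varepsilon}+2^{-k/2})$ we have both $X\le U(W)^{1/2}k^{3/2+\varepsilon}$ and $\sum(f_i-g_i)\le W^{1/2}$. The Borel–Cantelli lemma completes the proof. ∎

## 3. An inverse theorem for intersecting progressions

**Proposition 2.** *There is an absolute constant $C_0\ge2$ with the following property. Let $R\ge10$, $L=\exp((\log R)^{C_0})$, $K\in\mathbb N$ and $y_1,\dots,y_K\in\mathbb T$. Put*
$$E_a=\{x\in\mathbb T:\|ax-y_a\|\le1/(LK)\}.$$
*Then there is a set $Z\subset\mathbb T$ of at most $L$ points such that, for all but at most $K^2/R$ coprime pairs $(a,b)\in[K]^2$, every point of $E_a\cap E_b$ lies within $1/K$ of $Z$.*

If $E_a$ meets $E_b$, then $\|ay_b-by_a\|\le2/L$. We show that this can happen for many pairs only if a small multiple of $y_a$ is nearly linear in $a$ on a large set. We begin with two standard facts.

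**Lemma 3.** *Let $\alpha,\alpha_0\in\mathbb T$.*

*(a) If $\|k\alpha\|\le\beta<1/4$ for all $k\in[K]$, then $\|\alpha\|\le\beta/K$.*

*(b) Let $0<\eta\le1$, $H\ge2/\eta$ and $\beta\le\eta/8$. Suppose that $\|k\alpha+\alpha_0\|\le\beta$ for at least $\eta H$ out of $H$ consecutive integers $k$. Then some integer $1\le h\le2/\eta$ satisfies $\|h\alpha\|\le32\beta/(\eta^2H)$.*

*Proof.* (a) Represent $\alpha$ in $[-\beta,\beta]$. Induction gives $|k\alpha|\le\beta$ for all $k\le K$.

(b) Two of the given integers differ by some $h\le2/\eta$, so $\gamma:=\|h\alpha\|\le2\beta$. Assume $\gamma>0$. Along each residue class modulo $h$, the point $k\alpha+\alpha_0$ moves in steps of length $\gamma$. It passes through $[-\beta,\beta]$ at most $H\gamma/h+2$ times, with at most $4\beta/\gamma$ terms in each passage. Hence $\eta H\le4\beta H+8h\beta/\gamma$, which gives the claim. ∎

Next we treat the case where the relation holds on a complete product set.

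**Lemma 4.** *Let $A,B\subset[K]$ with $|A|,|B|\ge K/M$. Suppose that $\|ay_b-by_a\|\le\delta$ for all $(a,b)\in A\times B$, and that $\beta:=49M^4\delta<1/44$. Then there are an integer $1\le g\le M^2$ and $\theta\in\mathbb T$ with*
$$\|gy_c-c\theta\|\le11\beta/K\qquad(c\in A\cup B).$$

*Proof.* Let $g_A=\gcd A$, so that $g_A\le M$. We claim that each $g_Aj$ with $0\le j\le K$ is a signed sum of at most $7M^2$ elements of $A$, with repetition allowed.

Let $a_*=\max A\ge K/M$. The elements of $A$ are distinct modulo $a_*$ and generate the group $g_A\mathbb Z/a_*\mathbb Z$. Every unit ball in the resulting Cayley graph has at least $K/M$ elements. The unit balls about every third vertex of a geodesic are disjoint, so the diameter is at most $3M$. Thus $g_Aj$ differs from a signed sum of at most $3M$ elements of $A$ by a multiple of $a_*$. That multiple has size at most $4MK\le4M^2a_*$, which proves the claim. The same holds for $B$ and $g_B=\gcd B$.

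For $0\le j,k\le K$, fix such representations $g_Aj=\sum\pm a_i$ and $g_Bk=\sum\pm b_i$. Using the same signs, put
$$Y(j)=g_B\sum\pm y_{a_i},\qquad Y'(k)=g_A\sum\pm y_{b_i},\qquad g=g_Ag_B.$$
Summing the hypothesis gives
$$\|jY'(k)-kY(j)\|\le\beta,\tag{3}$$
and, for $a\in A$ and $b\in B$,
$$\|aY'(k)-kgy_a\|\le\beta,\qquad\|jgy_b-bY(j)\|\le\beta.\tag{4}$$

By (3) with $k=1$, we can write $Y(j)=jY'(1)+F(j)$ with $F$ real and $|F|\le\beta$. For $j+j'\le K$, the real number $e=F(j+j')-F(j)-F(j')$ satisfies $|e|\le3\beta$. By (3) it also satisfies $\|ke\|\le3\beta$ for all $k\in[K]$. Lemma 3(a) gives $|e|\le\Delta:=3\beta/K$.

The function $F_0(j)=F(j)-jF(K)/K$ has the same additive defects, and $F_0(K)=0$. Let $|F_0|$ attain its maximum $F_*$ at $j$, and put $j'=\min(j,K-j)$. Then $|F_0(j')|\ge F_*-\Delta$, so
$$F_*\ge|F_0(2j')|\ge2F_*-3\Delta.$$
Hence $F_*\le3\Delta$. With $\theta=Y'(1)+F(K)/K$, this says that $\|Y(j)-j\theta\|\le9\beta/K$ for all $j$.

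Now (3) and Lemma 3(a) give $\|Y'(k)-k\theta\|\le10\beta/K$. Substituting both estimates in (4), we get $\|k(gy_c-c\theta)\|\le11\beta$ for all $k\in[K]$ and $c\in A\cup B$. A last application of Lemma 3(a) finishes the proof. ∎

Call a quantity *moderate* if it is at most $\exp((\log R)^C)$ for an absolute constant $C$. Products of moderate quantities are moderate, and so is a moderate quantity raised to a power $(\log R)^{O(1)}$.

**Lemma 5.** *For $R\ge10$ there is a moderate $L_1$ with the following property. Let $K\ge L_1$ and $0<\delta\le1/L_1$. Suppose that $G\subset[K]^2$ has $|G|\ge K^2/R$, and that $\|ay_b-by_a\|\le\delta$ for $(a,b)\in G$. Then there are an integer $1\le g\le L_1$ and $\theta\in\mathbb T$ such that*
$$\|gy_a-a\theta\|\le L_1\delta/K\quad\text{and}\quad\|gy_b-b\theta\|\le L_1\delta/K$$
*for at least $K^2/L_1$ pairs $(a,b)\in G$.*

*Proof.* We take $L_1$ large enough that the size hypotheses of Lemmas 3 and 4 hold wherever they are used below. Regard $G$ as a bipartite graph, and discard every left vertex $a$ with fewer than $K/(2R)$ neighbours. At least $K^2/(2R)$ edges remain.

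Let $N=\lceil K/\delta\rceil$, and choose integers $0\le u_a<N$ with $\|y_a-u_a/N\|\le1/(2N)$. Let $S\subset\mathbb Z^2$ consist of the points $s_a=(a,u_a)$ for the remaining $a$. Define homomorphisms
$$\chi_b:\mathbb Z^2\to\mathbb T,\qquad\chi_b(a,u)=ay_b-bu/N.$$
Then $\chi_b(s_a)$ is always within $\delta$ of $ay_b-by_a$. In particular $\|\chi_b(s_a)\|\le2\delta$ on edges.

*Step 1: $S$ has many additive quadruples.* A subset of $[K]$ of size $t$ contains at least $t^4/(2K)$ quadruples with $a_1+a_2=a_3+a_4$. Summing over the neighbourhoods of all $b$ and using convexity gives a total of at least $K^4/(32R^4)$. There are at most $K^3$ such quadruples in $[K]$. So at least $K^3/(64R^4)$ of them have at least $K/(64R^4)$ common neighbours.

For such a quadruple put $u=u_{a_1}+u_{a_2}-u_{a_3}-u_{a_4}$. Every common neighbour $b$ satisfies $\|bu/N\|\le8\delta$. By Lemma 3(b), there is $1\le h\le R^{O(1)}$ such that $hu$ lies within $R^{O(1)}$ of a multiple of $N$. As $|u|<2N$, this leaves $R^{O(1)}$ possible values of $u$.

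One value therefore occurs for at least $K^3/R^{O(1)}$ quadruples. By Cauchy–Schwarz, the equation $s_1+s_2=s_3+s_4$ has at least that many solutions in $S$.

*Step 2: coordinates on part of $S$.* The Balog–Szemerédi–Gowers theorem gives $S'\subset S$ with $|S'|\ge K/R^{O(1)}$ and $|S'+S'|\le R^{O(1)}|S'|$. Let $P\subset2S'-2S'$ be the progression given by Sanders's theorem. It has rank $r\le(\log R)^{O(1)}$, the ratio $K/|P|$ is moderate, and $|P|\le|S'+P|\le R^{O(1)}K$. So a moderate number of translates of $P-P$ cover $S'$.

Choose the translate containing the most points of $S'$. We obtain a moderate $L_2$, a set $A_0$ of at least $K/L_2$ remaining left vertices, and representations
$$s_a=v_0+\sum_{i\le r}t_i(a)v_i\qquad(a\in A_0).$$
The vectors $t(a)$ are distinct points of the integer box $\prod_i[-2N_i,2N_i]$, which has at most $2^r|P|\le L_2K$ points.

*Step 3: passing to a product set.* At least $K^2/(2RL_2)$ edges leave $A_0$. At least half of them end at a vertex $b$ having at least $K/(4RL_2)$ neighbours in $A_0$. For such $b$, the vectors $t(a)$ of these neighbours have density at least $\eta=1/(4RL_2^2)$ in the box.

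Call an index $i$ *long* if $4N_i+1\ge2/\eta$. For long $i$, some line of the box in direction $i$ also carries density at least $\eta$. Lemma 3(b) gives $1\le h_i\le2/\eta$, depending on $b$, with
$$\|h_i\chi_b(v_i)\|\le\frac{64\delta}{\eta^2(4N_i+1)}.\tag{5}$$

Partition these vertices $b$ according to the tuple $(h_i)$, and let $B$ be the class receiving the most edges from $A_0$. Then partition $A_0$ according to the residues $t_i(a)\bmod h_i$ for long $i$ and the values $t_i(a)$ for the other $i$. Let $A$ be the class sending the most edges to $B$. Each partition has at most $(2/\eta)^r$ classes. Hence $A\times B$ contains at least $K^2/L_3$ edges, with $L_3$ moderate. Delete from $B$ the vertices with no neighbour in $A$.

By (5), $\|\chi_b(s_a-s_{a'})\|\le64r\delta/\eta^2$ for all $a,a'\in A$ and $b\in B$. Take $a'$ to be a neighbour of $b$. After enlarging $L_3$, we obtain
$$\|ay_b-by_a\|\le L_3\delta\qquad\text{for all }(a,b)\in A\times B.$$
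Since $|A|,|B|\ge K/L_3$, Lemma 4 completes the proof. ∎

*Proof of Proposition 2.* Choose $C_0$ so that $L\ge12L_1^2$. If $K\le L$, take $Z$ to be the multiples of $1/K$. Otherwise let $G$ be the set of coprime pairs with $E_a\cap E_b\ne\emptyset$, and let $\delta=2/L$. As long as $|G|\ge K^2/R$, apply Lemma 5 and delete from $G$ the pairs it produces. This stops after at most $L_1$ rounds. Let $Z$ consist of all solutions $z$ of $gz=\theta$, over all rounds. Then $|Z|\le L_1^2$.

Suppose that $(a,b)$ was deleted in a round with data $(g,\theta)$, and let $x\in E_a\cap E_b$. A real representative $\xi$ of $gx-\theta$ satisfies
$$\|a\xi\|,\ \|b\xi\|\le\frac{3L_1}{LK}\le\frac1{4K}.$$
If $i$ and $j$ are the integers nearest to $a\xi$ and $b\xi$, then $|bi-aj|\le1/2$. So $bi=aj$, and coprimality gives $a\mid i$. Hence $\|\xi\|\le1/(4K)$, and $x$ lies within $1/K$ of $Z$. ∎

## 4. Proof of Theorem A

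Let $A_q=\{x\in\mathbb T:qx\in I_q\}$. If $q=da$ and $r=db$ with $\gcd(a,b)=1$, then
$$|A_q\cap A_r|\le|I_q||I_r|+|I_r|/b.\tag{6}$$
To see this, use the measure-preserving map $x\mapsto dx$ to reduce to $d=1$. The overlap is then $\sum_{h\bmod ab}|(J+h/ab)\cap J'|$, where $J$ and $J'$ are arcs of lengths $|I_q|/a$ and $|I_r|/b$. Each point lies in at most $ab|J|+1$ of these translates of $J$, which gives (6).

Fix a large $W=2^k$. Let $Q$ be maximal with $\Psi(Q)\le W$, and put $T=W^4$. Monotonicity gives $\psi(q)\le W/q$ for $q\le Q$, and $\sum_{c\le Q/e}\psi(ec)\le W/e$ for all $e$. Hence for any function $F\ge0$,
$$\sum_{db\le Q}\psi(db)\,F(\min(d,b))\le2W\sum_{e\ge1}\frac{F(e)}e.\tag{7}$$
Define $R(t)=\exp\big((\tfrac12\log t)^{1/C_0}\big)$. This function is increasing, and $\sum_e1/(eR(e))<\infty$. For $t>T$ we have $10\le R(t)\le t^{1/4}$.

**Pruning.** Let $d>T$, and let $K>T$ be a power of two with $dK/2<Q$. Put $t=\min(d,K)$. Apply Proposition 2 with $R=R(t)$, so that $L=t^{1/2}$, taking $y_a$ to be the centre of $I_{da}$. Call the resulting set $Z_{d,K}$. If $K/R<a\le K$ and $da\le Q$, then
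$$|I_{da}|\le\frac{WR}{dK}\le\frac1{LK}.$$
For these $a$, therefore, $x\in A_{da}$ implies $dx\in E_a$.

For each $b\in(K/2,K]$ with $db\le Q$, delete from $A_{db}$ all $x$ such that $dx$ lies within $1/K$ of $Z_{d,K}$. Do this for all $d$ and $K$ as above, and let $A_q'$ be what remains of $A_q$. We apply Lemma 1 to the indicator functions of $A_q$ and $A_q'$.

**Loss.** The set $\{x:bx\in I_{db}\}$ has period $1/b$, so it meets an arc of length $2/K$ in measure at most $2\psi(db)/b$. The deletion associated with $(d,b)$ therefore has measure at most
$$2L\psi(db)/b\le4\psi(db)\min(d,b)^{-1/2}.$$
Here $\min(d,b)>T$. By (7), the total loss is $O(WT^{-1/2})=O(1)$.

**Excess.** By symmetry, consider only pairs $q=da\le r=db\le Q$ with $\gcd(a,b)=1$. By (6), each contributes at most $\psi(db)/b$. There are at most $b$ choices of $a$, so by (7) the pairs with $\min(d,b)\le T$ contribute $O(W\log W)$.

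Group the other pairs by $d$ and by the power of two $K$ with $K/2<b\le K$. By construction, $A'_{da}$ and $A'_{db}$ are disjoint unless $a\le K/R$ or $(a,b)$ is exceptional in Proposition 2. This leaves at most $2K^2/R$ pairs, which contribute
$$\ll\frac{K\psi(dK/2)}{R(\min(d,K))}\ll\sum_{K/4<c\le K/2}\frac{\psi(dc)}{R(\min(d,c))}.$$
By (7), the sum of this over $d$ and $K$ is $O(W)$.

Thus Lemma 1 applies with $U(W)=W\log W$. For any given height $Q'$, take $W$ to be the least power of two with $\Psi(Q')\le W$. Theorem A follows. ∎

## 5. Overlaps with admissible numerators

From now on, implied constants may depend on $m$, $n$ and any small exponents that appear. Put $\tilde\varphi(k)=k/\Lambda(k)$. We use the bounds $\Lambda(k)\le k$, $\Lambda(kl)\le\Lambda(k)\Lambda(l)$ and $\Lambda(k),\tau(k)\ll k^{\varepsilon}$.

In this section $n=1$ and $m\ge1$. For $q\in\mathbb N$, let $B_q$ have side $\psi_q$ and centre $y_q$, and let $\lambda_q=\psi_q/\Lambda(q)$. Define a function on $\mathbb T^m$ by
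$$f_q(x)=\#\{\mathbf u\text{ admissible for }q:\ qx-\mathbf u\in B_q\}.$$
It is a product of $m$ functions of one variable, and $\int f_q=\lambda_q^m$. For $q=da$ and $r=db$ with $\gcd(a,b)=1$, put
$$\kappa=\tilde\varphi(d)\min\Big(\frac{\psi_q}q,\frac{\psi_r}r\Big)\le\Lambda(ab)\min\Big(\frac{\lambda_q}a,\frac{\lambda_r}b\Big).\tag{8}$$

**Lemma 6.** *We have*
$$\int f_qf_r=(\lambda_q\lambda_r)^m+O\big(\tau(ab)^m\kappa^m\big)+O\big(\tau(ab)\kappa(\lambda_q\lambda_r)^{m-1}\big).$$
*For $m=1$ the two error terms coincide.*

*Proof.* By the product structure it suffices to treat $m=1$. Group the pairs of numerators $(u,v)$, taken modulo $(q,r)\mathbb Z$, according to $j=bu-av$. This gives
$$\int f_qf_r=\sum_{j\in\mathbb Z}\nu(j)H(j),\qquad H(t)=\Big|\Big(\frac{B_q}q+\frac t{dab}\Big)\cap\frac{B_r}r\Big|,\tag{9}$$
where $\nu(j)$ counts the admissible pairs with $bu-av=j$. The function $H$ is unimodal, with $\max H\le\kappa/\tilde\varphi(d)$ and $\int H=\psi_q\psi_r/d$. It vanishes unless
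$$|t+by_q-ay_r|\le(b\psi_q+a\psi_r)/2.\tag{10}$$

The solutions of $bu-av=j$ are $(u_0+as,v_0+bs)$, with $s$ taken modulo $d$. As in [PV], the Chinese remainder theorem gives
$$\nu(j)=\tilde\varphi(d)\prod_{\substack{p\in\mathcal P\\p\mid ab}}(1-\mathbf 1_{p\mid j})\prod_{\substack{p\in\mathcal P\\p\mid d,\ p\nmid ab}}\frac{p-2+\mathbf 1_{p\mid j}}{p-1}.\tag{11}$$
Indeed, if $p\mid a$, then $p\mid u$ exactly when $p\mid j$. If moreover $p\mid d$, then the condition $p\nmid v$ excludes one class of $s$ modulo $p$. The case $p\mid b$ is symmetric. If $p\mid d$ and $p\nmid ab$, two classes of $s$ are excluded, and they coincide exactly when $p\mid j$.

Expand (11) as $\nu(j)=\sum_ec_e\mathbf 1_{e\mid j}$. Then
$$\sum_e|c_e|\le\tau(ab)\tilde\varphi(d),\qquad\sum_e\frac{c_e}e=\frac{\tilde\varphi(d)}{\Lambda(dab)}=\frac d{\Lambda(q)\Lambda(r)}.$$
By unimodality, $\sum_{j\in e\mathbb Z}H(j)=e^{-1}\int H+O(\max H)$. So (9) equals $\lambda_q\lambda_r+O(\tau(ab)\kappa)$. ∎

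The next result plays the role of Proposition 2. It has to allow $\psi_q$ to be large even when $\lambda_q$ is small. Put $\eta=1/(20m)$.

**Proposition 7.** *Let $d\ge1$ and $K\ge4$. Let $\mathcal A\subset[K]$ satisfy $\lambda_{da}\le K^{-10}$ for all $a\in\mathcal A$. For each $b\in\mathcal A$ with $b>K/2$, one can choose at most $K^{1/2}$ classes in $(\mathbb Z/b\mathbb Z)^m$ so that the following holds. Let $g_{db}$ be obtained from $f_{db}$ by discarding the numerators in these classes. Then*
$$\int(f_{db}-g_{db})\le K^{1/2}\big(\lambda_{db}/\tilde\varphi(b)\big)^m.\tag{12}$$
*Moreover, $\int f_{da}g_{db}\ll\kappa^m$ for all coprime $a<b$ in $\mathcal A$ with $b>K/2$. For all but $O(K^{2-4\eta})$ of these pairs,*
$$\int f_{da}g_{db}\ll K^{-1/2}\kappa^m.\tag{13}$$

*Proof.* The admissible residues modulo $db$ are equally distributed among the $\tilde\varphi(b)$ admissible residues modulo $b$. So (12) holds for any choice of classes.

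Write $\Lambda_0=\Lambda(d)$, and note that $\psi_{da}\le\Lambda_0K^{-9}$ for $a\in\mathcal A$. Fix a pair $(a,b)$ and one coordinate. By (10), the sum (9) is supported on the interval $J$ defined by
$$|j+by_{da}-ay_{db}|\le\Lambda_0K^{-8}.\tag{14}$$
Put $\omega(j)=\Lambda(\gcd(j,d))$. Formula (11) gives
$$\nu(j)\le\tilde\varphi(d)\min\big(1,\ \Lambda(ab)\,\omega(j)/\Lambda_0\big).\tag{15}$$
Call $j$ *resonant* if $\omega(j)\ge\Lambda_0/K$. If $j_1,\dots,j_s$ are resonant and $e=\gcd(d,j_1,\dots,j_s)$, then $\Lambda_0/\Lambda(e)\le\prod_i(\Lambda_0/\omega(j_i))$. Hence
$$e\ge\Lambda(e)\ge\Lambda_0K^{-s}.\tag{16}$$
The interval $J$ has length $z=2\Lambda_0K^{-8}$. By (16) with $s=2$, it contains at most one resonant integer.

*Step 1: non-resonant integers.* We claim that
$$\sum_{j\in J\text{ non-resonant}}\omega(j)\ll\Lambda_0/K.\tag{17}$$
If $z<1$ there is at most one term, and (17) is clear. Otherwise $\Lambda_0\ge K^8/2$. Write $\omega=\omega_1\omega_2$, where $\omega_1$ comes from the primes $p\le z$ and $\omega_2$ from the primes $p>z$. Mertens's estimate gives $\omega_1\ll\log(2z)$. Summing over squarefree $e$ composed of primes $p\le z$, we also have
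$$\sum_{j\in J}\omega_1(j)\le\sum_e\frac{z/e+1}{\varphi(e)}\ll z+\log(2z)\ll z.$$

A prime $p>z$ divides at most one integer of $J$, so $\prod_{j\in J}\omega_2(j)\le\Lambda_0$. Thus $O(\log\Lambda_0)$ integers have $\omega_2\ge2$, and at most one has $\omega_2>\Lambda_0^{1/2}$. If that one is non-resonant, it contributes at most $\Lambda_0/K$. The sum in (17) is therefore
$$\ll z+\Lambda_0^{1/2}(\log\Lambda_0)^2+\Lambda_0/K\ll\Lambda_0/K,$$
as claimed.

By (15) and (17), the non-resonant terms of (9) contribute $O(\kappa\Lambda(ab)/K)=O(K^{-1/2}\kappa)$. The resonant term, if present, contributes at most $\kappa$. Multiplying over the coordinates gives $\int f_{da}f_{db}\ll\kappa^m$.

Call $(a,b)$ an *edge* if (14) has a resonant solution in every coordinate, and let $j_{ab}\in\mathbb Z^m$ be the vector of these solutions. Non-edges satisfy (13). For an edge, all but $O(K^{-1/2}\kappa^m)$ of the overlap comes from numerators with $b\mathbf u-a\mathbf v=j_{ab}$. These numerators $\mathbf v$ lie in the single class
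$$c(a,b)=-a^{-1}j_{ab}\in(\mathbb Z/b\mathbb Z)^m.$$
So an edge also satisfies (13) if this class is discarded.

*Step 2: four-cycles.* Suppose that $(a,b)$, $(a',b)$, $(a,b')$ and $(a',b')$ are edges, and put
$$X=a'b'j_{ab}-ab'j_{a'b}-a'bj_{ab'}+abj_{a'b'}.$$
When we substitute (14), the centres cancel. Hence $|X|\le4\Lambda_0K^{-6}<\Lambda_0K^{-4}$. By (16), each coordinate of $X$ is divisible by an integer of size at least $\Lambda_0K^{-4}$. So $X=0$.

Reducing modulo $b$ and using $\gcd(aa',b)=1$, we find
$$b'\big(c(a,b)-c(a',b)\big)\equiv0\pmod b.$$
Thus, as $a$ ranges over the common neighbours of $b$ and $b'$, the class $c(a,b)$ takes at most $\gcd(b,b')^m$ values.

*Step 3: pruning.* For each $b$, discard every class that equals $c(a,b)$ for at least $K^{1/2}$ values of $a$. There are at most $K^{1/2}$ such classes. Let $G$ be the set of edges whose class is not discarded. By Step 2, the number of common neighbours of $b$ and $b'$ in $G$ is at most
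$$\min\big(K,\ \gcd(b,b')^mK^{1/2}\big)\le\gcd(b,b')K^{1-1/(2m)}.$$
By Cauchy–Schwarz,
$$|G|^2\le K\sum_{b,b'\le K}\gcd(b,b')K^{1-1/(2m)}\ll K^{4-1/(2m)}\log K.$$
Hence $|G|\ll K^{2-4\eta}$, and (13) holds outside $G$. ∎

## 6. Weighted GCD sums

Let $w:\mathbb N\to[0,\infty)$ be finitely supported, with total mass $V=\sum_qw(q)>0$. Sums in this section run over $e\ge1$ and coprime $1\le a\le b$, unless indicated otherwise.

**Lemma 8.** *If $0<\alpha\le1/2$ and $\sigma>1-\alpha$, then*
$$\sum_{e,a,b}\big(w(ea)w(eb)\big)^\sigma(ab)^{-\alpha}\ll_{\sigma,\alpha}V^{2\sigma}.$$

*Proof.* Normalise so that $V=1$. For $q=ea$ and $r=eb$, we have $(ab)^{-\alpha}=\gcd(q,r)^{2\alpha}/(qr)^\alpha$. This kernel is positive semidefinite, because $k^{2\alpha}=\sum_{l\mid k}l^{2\alpha}\prod_{p\mid l}(1-p^{-2\alpha})$. So the square root of its quadratic form is a seminorm.

By Dyer–Harman and Hölder's inequality, the indicator of a finite set $\mathcal S$ has seminorm $O(|\mathcal S|^{1-\alpha+\varepsilon})$. The set where $2^{-i-1}<w\le2^{-i}$ has at most $2^{i+1}$ elements. So the restriction of $w^\sigma$ to it has seminorm $O(2^{i(1-\alpha-\sigma+\varepsilon)})$. For small $\varepsilon$ this is summable over $i\ge0$. ∎

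Put
$$D(e,a,b)=\min\big(w(ea)/a^2,\ w(eb)/b^2\big).$$

**Lemma 9.** *Let $T\ge\max(V,2)$ and $0<\gamma\le1/10$.*

*(a) The sum of $b^\gamma D(e,a,b)$ over triples with $b\le T$ is $O(VT^\gamma)$.*

*(b) The sum of $b^\gamma D(e,a,b)$ over triples with $b>T$ and $\max(w(ea),w(eb))>(2b)^{-10m}$ is $O(V)$.*

*(c) Fix $e$ and $K$. The sum of $D(e,a,b)$ over all pairs with $K/2<b\le K$ is $O\big(K^{-1}\sum_{c\le K}w(ec)\big)$. The sum over any $O(K^{2-4\eta})$ of these pairs is $O\big(K^{-1-\eta}\sum_{c\le K}w(ec)\big)$.*

*Proof.* Part (a) and the first claim of (c) follow from $D\le w(eb)/b^2$, since there are at most $b$ values of $a$.

For (b), let $w_-\le w_+$ be the two weights, and put $\theta=1/(100m)$. We have $w_+\ge Vb^{-21m}$. Also $D\le w_-$ and $D\le(w_-w_+)^{1/2}/(ab)$. Taking a weighted geometric mean of these two bounds,
$$D\le(w_-w_+)^{(1+\theta)/2}\,w_+^{-\theta}(ab)^{\theta-1}\le V^{-\theta}(w_-w_+)^{(1+\theta)/2}(ab)^{-3/4}.$$
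Now apply Lemma 8 with $\alpha=1/2$ and $\sigma=(1+\theta)/2$.

For the second claim of (c), call $b$ *heavy* if it occurs in more than $K^{1-\eta}$ of the chosen pairs. There are $O(K^{1-3\eta})$ heavy values. If $b$ is not heavy, or if $a\le K^{1-\eta}$, use $D\le4w(eb)/K^2$. Each $b$ occurs in at most $K^{1-\eta}$ such pairs. For the remaining pairs use $D\le w(ea)K^{-2+2\eta}$. Each $a$ occurs in $O(K^{1-3\eta})$ of those. Both contributions are of the required size. ∎

## 7. Proof of Theorem B

We treat the vectors $\mathbf q$ whose first nonzero coordinate is positive, listed in order of increasing norm. The other half is handled identically, and the two counts are added.

Fix $0<\gamma<\eta$ and a large $W=2^k$, and put $T=W^4$. Let $Q$ be maximal with $\Phi(Q)\le W$, and set $\psi(\mathbf q)=0$ for $|\mathbf q|>Q$. We verify (2) with $U(W)=W^{1+4\gamma}$.

**Reduction to rays.** Write $\mathbf q=q\mathbf v$, with $\mathbf v$ primitive and $q=\gcd\mathbf q$. The function $f_{\mathbf q}(x)$ counting admissible numerators is a function of the kind in Section 5, evaluated at $\mathbf vx\in\mathbb T^m$. The pruned function will also depend only on $\mathbf vx$.

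For non-parallel $\mathbf v$ and $\mathbf v'$, the map $x\mapsto(\mathbf vx,\mathbf v'x)$ is a surjective homomorphism of tori. So $\mathbf vx$ and $\mathbf v'x$ are independent and uniform, and such pairs contribute no excess. It remains to consider pairs $(a\mathbf e,b\mathbf e)$, where $\mathbf e=d\mathbf v$ and $a\le b$ are coprime.

**Weights.** To each $\mathbf e=d\mathbf v$ we attach a weight function $w$, an integer $e$ and a factor $s(\mathbf e)$.

- In case (I), there is one weight function for each ray, namely $w(c)=\lambda(c\mathbf v)^m$. Put $e=d$ and $s(\mathbf e)=1$.
- In case (II), there is a single weight function, $w(c)=c^{n-1}\psi(c)$, where $\psi(c)$ is the value of $\psi$ at norm $c$. Put $e=|\mathbf e|$ and $s(\mathbf e)=e^{1-n}$.

In both cases, for every $c\ge1$,
$$\lambda(c\mathbf e)^m\le w(ce),\qquad\big(\lambda(c\mathbf e)/c\big)^m\le s(\mathbf e)\,w(ce)/c^2.\tag{18}$$
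By (8), the pair $(a\mathbf e,b\mathbf e)$ therefore satisfies
$$\tau(ab)^m\kappa^m\ll s(\mathbf e)\,b^\gamma D(e,a,b).\tag{19}$$

The masses $V$ of the weight functions add up to at most $W$. In case (I) this is clear. In case (II), the Chinese remainder theorem gives
$$\sum_{t=1}^c\frac1{\Lambda(\gcd(t,c))}=c\prod_{p\mid c,\ p\in\mathcal P}(1-p^{-2})\ge\frac c2.$$
Considering the vectors $(\pm c,t,\dots)$, we get
$$\sum_{\mathbf q\in\mathbb Z^n,\ |\mathbf q|=c}\lambda(\mathbf q)\ge c^{n-1}\psi(c),\tag{20}$$
and so $V\le\Phi(Q)\le W$.

For a given weight function and a given $e$, the factors $s(\mathbf e)$ add up to $O(1)$. A sum over $\mathbf e$ weighted by $s(\mathbf e)$ thus reduces to a sum over $e$ and over the weight functions.

**Pruning and loss.** For each $\mathbf e=d\mathbf v$ and each power of two $K>T$, apply Proposition 7 on the ray of $\mathbf v$, with
$$\mathcal A=\{a\in[K]:w(ae)\le K^{-10m}\}.$$
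Its hypothesis holds by (18). Obtain $g_{\mathbf q}$ from $f_{\mathbf q}$ by discarding all the classes that arise from factorisations $\mathbf q=b\mathbf e$. By (12) and (18), the loss is
$$\ll\sum_{\mathbf e}s(\mathbf e)\sum_{b>T}b^{-3/2+\gamma}w(be)\ll WT^{-1/2+\gamma}\ll1.$$

**Excess from pairs covered by Proposition 7.** These are the pairs with $b>T$ and $a,b\in\mathcal A$, where $K$ is the power of two with $K/2<b\le K$. By Proposition 7, (19) and Lemma 9(c), their contribution for given $\mathbf e$ and $K$ is
$$\ll s(\mathbf e)K^{\gamma-1-\eta}\sum_{c\le K}w(ce).$$
We have $\sum_e\sum_{c\le K}w(ce)\le KV$. So the total over all $\mathbf e$ and $K$ is $\ll W\sum_KK^{\gamma-\eta}\ll W$.

**Excess from the other pairs.** Each remaining pair has $b\le T$ or $\max(w(ae),w(be))>(2b)^{-10m}$. This includes the diagonal $a=b=1$. We use $g\le f$ and Lemma 6. By (19) and Lemma 9(a) and (b), the first error term contributes $O(WT^\gamma)=O(W^{1+4\gamma})$.

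The second error term needs separate treatment only in case (I), where $w=\lambda^m\le1$. By (8) it is
$$\ll\big(w(ae)w(be)\big)^{1-1/(2m)}(ab)^{-1/2+\gamma}\le\big(w(ae)w(be)\big)^{1/2+2\gamma}(ab)^{-1/2+\gamma}.$$
By Lemma 8, this sums to $O(V^{1+4\gamma})$ on each ray, and hence to $O(W^{1+4\gamma})$ in total.

This proves (2). As $\gamma$ can be taken arbitrarily small, Lemma 1 gives Theorem B. ∎

## 8. Proofs of the corollaries

*Proof of Corollary C.* Apply Theorem B to the cubes defined by (1). Take $\mathcal P$ empty for (a), and equal to the set of all primes for (b). To ensure $\lambda\le1$, first shrink the cubes. In case (I), shrink so that $\lambda$ becomes $\min(\lambda,1)$. In case (II), cap the side lengths at $1$. Divergence is preserved, in case (II) by (20). ∎

*Proof of Corollary D.* For $(n,m)=(2,1)$ this follows from Corollary C(b) and (20). Now let $n=1$ and $m\in\{1,2\}$. We may assume $|B_q|\le1$. Put $\Phi(Q)=\sum_{q\le Q}|B_q|$. By Theorem A or B, the number of solutions with $1\le q\le Q$ is almost surely asymptotic to $\Phi(Q)$.

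Let $N_p(Q)$ count the solutions with $p\mid\gcd(\mathbf u,q)$. These correspond to the solutions for the cubes $p^{-1}B_{pc}$ with $c\le Q/p$. Therefore
$$\mathbb EN_p(Q)=p^{-m}\sum_{c\le Q/p}|B_{pc}|\le\Phi(Q)/p^2,$$
where we use monotonicity if $m=1$. Almost surely $\limsup N_p/\Phi\le p^{-2}$ for every $p$. This follows from the same theorems, or from Borel–Cantelli when the series for $p$ converges.

Recall that $\sum_pp^{-2}<1/2$. For every $P$, almost every $x$ with only finitely many primitive solutions must therefore satisfy
$$\liminf_{Q\to\infty}\Phi(Q)^{-1}\sum_{p>P}N_p(Q)\ge1/2.$$
By Fatou's lemma, the left side has expectation at most $1/P$. So the set of such $x$ has measure at most $2/P$ for every $P$, and is null. ∎
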